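\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem*{conjecture}{Conjecture}

\newcommand{\Mb}{\overline{M}_g}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}

\title[Grafting bounds for effective divisors]{Grafting bounds for effective divisors on subvarieties of $\overline{M}_g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every subvariety of $\Mb$ which meets $M_g$ and has codimension at most
$cg/\log g$ has slope at least $c/\log^2 g$, where $c>0$ is an absolute
constant. The order of the bound is optimal. The proof is a maximum
principle for grafted surfaces. A bound of order $1/g^2$ persists down to
dimension $g-1$.
\end{abstract}


\maketitle

\section{Slope}
Let $g\geq 2$. On the moduli space $\Mb$ of stable complex curves, consider
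the Hodge class $\lambda$, the boundary classes $\delta_i$ of the moduli
stack, and
$$\delta=\sum_{i=0}^{\lfloor g/2\rfloor}\delta_i,\qquad \kappa=12\lambda-\delta .$$
By \cite{CH}, $\kappa$ is ample and $\kappa-\lambda$ is nef.

Throughout, $Z\subset\Mb$ is an irreducible closed subvariety of positive
dimension which meets $M_g$, and $p$ is its codimension. Nothing is assumed
about the degree, the singularities, or the position of $Z$. Define
\begin{align*}
s(Z)&=\inf\{\,s>0 : s\lambda-\delta \text{ is pseudoeffective on } Z\,\},\\
s_0(Z)&=\inf\{\,s>0 : s\lambda-\delta_0 \text{ is pseudoeffective on } Z\,\},
\end{align*}
where divisors are taken on the normalization. Then $s_0(Z)\leq s(Z)\leq 11$.
An effective divisor on $Z$ of class $\alpha\lambda-\sum\beta_i\delta_i$,
with $\alpha,\beta_i>0$, satisfies
$$\frac{\alpha}{\beta_0}\geq s_0(Z),\qquad \frac{\alpha}{\min\beta_i}\geq s(Z).$$
Dually, if $0<s<s(Z)$, then $Z$ is covered by curves on which
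$\deg\delta>s\deg\lambda$, see \cite{BDPP}.

Pandharipande \cite{P} proved $s_0(\Mb)\geq \frac{60}{g+4}$, and Bakker and
Grushevsky \cite{BG} recently showed that $s(\Mb)$ has order $1/\log^2g$.
Neither result restricts to $Z$, since an effective divisor on $Z$ need not
extend to $\Mb$. For example, $s(Z)=0$ if $Z$ misses the boundary. We will
bound the slopes of $Z$ from below in terms of $g$ and $p$ alone. The
results are Theorems \ref{main} and \ref{diaz}.

\section{Metrics}\label{metrics}
Choose a normal projective variety $B$ and a stable curve
$\pi:\mathcal C\to B$ whose moduli map is finite with image $Z$. Such a
family exists because the moduli stack has a finite cover by a projective
variety \cite{Lo}. Let $B^\circ\subset B$ be the locus where the fiber $X_b$
is smooth.

The two slopes are treated together. Let $\delta_*$ be $\delta$ or
$\delta_0$. If $\delta_*=\delta$, all nodes and all essential simple closed
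curves are said to be {\em counted}. If $\delta_*=\delta_0$, only the
nonseparating ones are counted. In Sections \ref{metrics} and
\ref{cylinders}, we assume
\begin{equation}\label{hyp}
\kappa-T\delta_*\ \text{ is pseudoeffective on } Z,\qquad 0<L<2\pi\sqrt T .
\end{equation}
Fix a rational number $t$ with $L^2/4\pi^2<t<T$. The class
$\kappa-t\delta_*$ is big on $B$, and bigness is an open condition. Hence,
for a small rational $t'>0$ and a suitable integer $a>0$, there is a nonzero
section
$$\sigma\in H^0\big(B,\kappa^{a}(-at\,\delta_*-at'(\delta-\delta_*))\big)
\subset H^0(B,\kappa^a).$$

We represent $\kappa$ by the Deligne pairing
$\langle\omega_\pi,\omega_\pi\rangle$, see \cite[\S 6]{De}. A smooth
conformal metric $\rho$ on $X_b$, of curvature $K_\rho$, induces a Hermitian
metric on $\omega$ with Chern form $c_1=-\frac1{2\pi}K_\rho\,dA_\rho$. The
associated norm on the pairing is
\begin{equation}\label{del}
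\log\|\langle l,m\rangle\|_\rho=\int_{X_b}\log\|m\|\,c_1
+\sum_x \operatorname{ord}_x(m)\log\|l(x)\|,
\end{equation}
for meromorphic differentials $l,m$ with disjoint divisors. The norm is
symmetric in the two factors. Two facts about a smooth Hermitian metric on
the relative dualizing sheaf will be used. For a smooth family, the Chern
form of the pairing is the fiber integral of $c_1^2$ \cite{De}. For a flat
projective family, the norm is continuous on the whole base \cite{Mo}.

For $b\in B^\circ$, define the {\em energy}
$$E(b,\rho)=\frac{2\pi}{a}\log\|\sigma(b)\|_\rho+\Area(\rho)\ \in[-\infty,\infty).$$
Replacing $\rho$ by $e^{2u}\rho$ subtracts from \eqref{del} the integral of
$u$ against the sum of the old and the new Chern forms. The new curvature
form is $(K_\rho-\Delta u)\,dA_\rho$, so
\begin{equation}\label{var}
E(b,e^{2u}\rho)=E(b,\rho)+\int_{X_b}\big(|\nabla u|^2+2K_\rho u+e^{2u}-1\big)\,dA_\rho .
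\end{equation}
We use \eqref{var} to define $E$ for conformal metrics of class $C^{1,1}$.
By integration by parts, \eqref{var} then holds for any two such metrics.

\begin{lemma}\label{ref}
There are smooth conformal metrics $h_b$ on the curves $X_b$, for
$b\in B^\circ$, such that $E(b,h_b)$ is bounded above and every loop
homotopic to a counted curve has $h_b$-length at least $L$.
\end{lemma}

\begin{proof}
Near a node of a fiber, $\mathcal C$ has a chart
$$zw=q(b),\qquad |z|,|w|<1,$$
on which $dz/z$ generates $\omega_\pi$. Put $\tau=t$ if the node is counted
and $\tau=t'$ otherwise. For each of these two types of node, fix
$r\in(0,\sqrt\tau)$, with $r>L/2\pi$ in the counted case. The metrics
$r\,|dz/z|$ define smooth Hermitian metrics on $\omega_\pi$ in the charts.
They agree along the locus of nodes, since $dz/z$ has residues $\pm1$. Patch
them with arbitrary metrics elsewhere by a partition of unity.

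After shrinking and rescaling the charts, we may cover the locus of nodes by
finitely many charts in which the metric is $\varphi\,|dz/z|$, with
$r/2<\varphi<\sqrt\tau$, and with $\varphi>L/2\pi$ in the counted case. A
loop which lies in one of the charts and is homotopic to a counted curve
then has length at least $L$. By compactness, there are a neighborhood $U$
of the nodes and $\eta>0$ such that any essential loop in a smooth fiber
which lies in none of the charts has length at least $\eta$ outside $U$.
Multiply the metric by a smooth function $\geq1$ which equals $1$ near the
nodes and is large outside $U$. The resulting metrics $h_b$ satisfy the
length condition.

Let $b_0\in B$, and index the nodes of $X_{b_0}$ by $j$. For $b\in B^\circ$
near $b_0$,
$$\Area(h_b)\leq -2\pi\sum_j\tau_j\log|q_j(b)|+O(1).$$
The section $\sigma$ is divisible by $\prod q_j^{a\tau_j}$, and the Deligne
norm is continuous. Therefore
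$$\frac{2\pi}a\log\|\sigma(b)\|_{h_b}\leq 2\pi\sum_j\tau_j\log|q_j(b)|+O(1).$$
Add the two inequalities and use the compactness of $B$.
\end{proof}

\section{Cylinders}\label{cylinders}
Let $Y$ be a closed hyperbolic surface of genus $g$ with disjoint simple
closed geodesics $\gamma_1,\dots,\gamma_k$ of lengths $\ell_i$. For
$\theta\in\mathbb R^k_{\geq0}$, the {\em grafted} surface is obtained by
cutting along each $\gamma_i$ and inserting a flat cylinder of circumference
$\ell_i$ and height $\theta_i$. Its metric is of class $C^{1,1}$: across a
seam, the line element is $|dz|/\cos(\operatorname{Im}z)$ on one side and
$|dz|$ on the other. Collapsing the cylinders does not increase lengths, so
every loop homotopic to $\gamma_i$ has length at least $\ell_i$. By Scannell
and Wolf \cite{SW}, for fixed $\theta$ and fixed isotopy classes $\gamma_i$,
the map from $Y$ to the grafted conformal structure is a homeomorphism of
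Teichm\"uller space $\mathcal T_g$.

Call a grafted metric {\em $L$-grafted} if every cylinder of positive height
has circumference $L$ and a counted core curve. Cylinders of height $0$ are
discarded. In particular, a hyperbolic metric is $L$-grafted.

\begin{lemma}\label{exist}
Let $\gamma_1,\dots,\gamma_k$ be disjoint, pairwise nonisotopic, counted
curves on a Riemann surface $X$ of genus $g$. Then $X$ has an $L$-grafted
conformal metric in which every loop homotopic to some $\gamma_i$ has length
at least $L$.
\end{lemma}

\begin{proof}
Let $Y(\theta)$ be the hyperbolic surface whose grafting by $\theta$ is $X$.
Grafting with heights $|\theta_i|$ defines a continuous bijection of
$\mathbb R^k\times\mathcal T_g$ over $\mathbb R^k$, which is a homeomorphism
by invariance of domain. So the length $\ell_i(\theta)$ of $\gamma_i$ on
$Y(\theta)$ is continuous in $\theta$. The ratio $\theta_i/\ell_i(\theta)$
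is the modulus of an annulus in $X$ with core $\gamma_i$, and is therefore
bounded. Choose $R>0$ so that $\theta_i=R$ implies $\ell_i(\theta)>L$.

Map the cube $[0,R]^k$ to itself by sending $\theta_i$ to the point of
$[0,R]$ nearest to $\theta_i+L-\ell_i(\theta)$. By Brouwer's theorem, there
is a fixed point. At the fixed point $\theta_i<R$ and
$\ell_i(\theta)\geq L$, with $\ell_i(\theta)=L$ whenever $\theta_i>0$.
\end{proof}

\begin{lemma}\label{min}
Let $\rho$ be an $L$-grafted metric on $X_b$ with hyperbolic part $\Sigma$.
Let $e^{2u}\rho$ be a $C^{1,1}$ metric in which all loops homotopic to the
cores of the cylinders of $\rho$ have length at least $L$. Then
$$E(b,e^{2u}\rho)\geq E(b,\rho)+\int_\Sigma (e^u-1)^2\,dA_\rho .$$
\end{lemma}

\begin{proof}
Apply \eqref{var} and drop the gradient term. On $\Sigma$, the remaining
integrand is $e^{2u}-1-2u\geq(e^u-1)^2$. On a cylinder it is $e^{2u}-1$. The
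cylinder is foliated by circles of $\rho$-length $L$, and on each of them
$$\int e^{2u}\,ds\geq \frac1L\Big(\int e^u\,ds\Big)^2\geq L .$$
So the cylinders contribute nonnegatively.
\end{proof}

The codimension of $Z$ enters in the next step.

\begin{lemma}\label{max}
Let $\rho$ be an $L$-grafted metric on $X_b$ with $k>p$ cylinders and finite
energy. Then there are $b'\in B^\circ$ and an $L$-grafted metric $\rho'$ on
$X_{b'}$, with fewer than $k$ cylinders, such that
$E(b',\rho')\geq E(b,\rho)$.
\end{lemma}

\begin{proof}
Attach half-infinite flat cylinders to the $2k$ boundary circles of the
hyperbolic part $\Sigma$. They are punctured unit discs with coordinates
$z_i,w_i$ and metrics $\frac L{2\pi}|dz_i/z_i|$ and
$\frac L{2\pi}|dw_i/w_i|$. The coordinates extend a little into $\Sigma$,
say to neighborhoods of disjoint closed discs of radius $r>1$. Plumbing by
$z_iw_i=q_i$ gives a holomorphic family of stable curves $X_q$ over
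$$P=\{q\in\mathbb C^k:|q_i|<r^2\}.$$
If all $0<|q_i|\leq1$, then $X_q$ carries an $L$-grafted metric $\rho_q$. It
consists of $\Sigma$ and cylinders of heights $-\frac L{2\pi}\log|q_i|$, so
\begin{equation}\label{area}
\Area(\rho_q)=4\pi(g-1)-\frac{L^2}{2\pi}\sum_i\log|q_i| .
\end{equation}
The given surface $(X_b,\rho)$ occurs at a point with all $0<|q_i|<1$.

On the punctured surface, choose a smooth conformal metric which is given by
the same flat formulas on the discs of radius $r$. It induces a smooth
Hermitian metric on the relative dualizing sheaf of the family over $P$. The
Chern form vanishes on the necks and is pulled back from a fixed curve
elsewhere, so its square is zero. Hence the induced norm $\|\cdot\|$ on
$\kappa$ is flat where $\prod q_i\neq0$. The norm is continuous on all of
$P$: in \eqref{del}, choose $l,m$ with divisors away from the nodes, and
note that $c_1$ is supported in the fixed part of the surface. A continuous
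function which is pluriharmonic off a divisor is pluriharmonic. Thus
$\|\cdot\|$ is flat on $P$.

The smooth metric on $X_q$ agrees with $\rho_q$ on the cylinders, and on
$\Sigma$ neither metric depends on $q$. By \eqref{var}, the ratio of
$\|\cdot\|_{\rho_q}$ to $\|\cdot\|$ is a constant.

Let $V$ be the reduced fiber product of $P$ and $B$ over the moduli stack.
Its points are triples consisting of $q\in P$, $b'\in B$, and an isomorphism
$X_q\cong X_{b'}$. The map $V\to P$ is finite. Since the stack is smooth,
$V$ is locally cut out of $P\times B$ by $3g-3$ equations. Therefore
$$\dim V\geq k-p\geq1\quad\text{at every point of }V.$$
The divisor $\delta_*$ is defined on $P$ by $\prod q_i$. So
$\sigma=\sigma'\prod q_i^{at}$ on $V$, for a holomorphic section $\sigma'$
of $\kappa^a$. Consider
$$F=\frac{2\pi}a\log\|\sigma'\|+\Big(2\pi t-\frac{L^2}{2\pi}\Big)\sum_i\log|q_i| .$$
The norm is flat and the second coefficient is positive, so $F$ is
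plurisubharmonic on $V$, possibly $-\infty$ on some components. By
\eqref{area}, $F$ differs from $E(b',\rho_q)$ by a constant wherever all
$0<|q_i|\leq 1$.

The part of $V$ over the closed unit polydisc is compact. Every point of $V$
lies on a holomorphic disc along which $q$ is nonconstant. Hence, for
$\eta>0$, the function $F+\eta\sum|q_i|^2$ has no finite local maximum.
Letting $\eta\to0$, we see that the maximum of $F$ over the closed unit
polydisc is attained at a point where some $|q_i|=1$. The maximum is finite,
so no $q_j$ vanishes there. Take $\rho'=\rho_q$ at this point.
\end{proof}

Let $E_{\max}$ be the supremum of the energy over all $b\in B^\circ$ and all
$L$-grafted metrics on $X_b$. Since $\sigma\neq0$, we have
$E_{\max}>-\infty$. Lemma \ref{min} gives $E(b,\rho)\leq E(b,h_b)$, so
$E_{\max}<\infty$ by Lemma \ref{ref}.

Fix $0<\ell<L$. Choose $w>0$ with
$$\ell\cosh w\leq\frac{\ell+L}2,\qquad \sinh w\,\sinh\frac\ell2<1,$$
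and put $\eta=w(L-\ell)^2/(2L)$. By repeated use of Lemma \ref{max}, there
is an $L$-grafted metric $\rho$ on some $X_b$ with at most $p$ cylinders and
$$E(b,\rho)>E_{\max}-\eta .$$

Suppose the interior of its hyperbolic part $\Sigma$ contains a counted
simple closed geodesic $\alpha$ of length at most $\ell$. Apply Lemma
\ref{exist} to $\alpha$ and the cores of the cylinders of $\rho$, and let
$e^{2u}\rho$ be the resulting $L$-grafted metric. By the collar lemma
\cite[Chapter 4]{Bu}, the $w$-neighborhood of $\alpha$ is an annulus in
$\Sigma$. It is foliated by equidistant curves, each of length at most
$(\ell+L)/2$ for $\rho$ and at least $L$ for $e^{2u}\rho$. On each of these,
Cauchy--Schwarz gives
$$\int(e^u-1)^2\,ds\geq\frac{(L-\ell)^2}{4L}.$$
Integrating across the annulus and using Lemma \ref{min}, we find
$$E(b,e^{2u}\rho)\geq E(b,\rho)+\eta>E_{\max},$$
which is impossible. Collapsing the cylinders of $\rho$ yields the following
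statement, in which only the codimension of $Z$ remains.

\begin{proposition}
Assume \eqref{hyp} and let $0<\ell<L$. There is a closed hyperbolic surface
$Y$ of genus $g$ with $k\leq p$ disjoint simple closed geodesics $\gamma_i$
of length $L$ such that every counted simple closed geodesic in
$Y\smallsetminus\bigcup\gamma_i$ is longer than $\ell$.
\end{proposition}

\section{Calculation}
It remains to find short geodesics. Let $\Sigma$ be the surface $Y$ of the
Proposition cut along the $\gamma_i$. It may be disconnected. Its area is
$A=4\pi(g-1)$, and its boundary has length $2kL$. Let $\widehat\Sigma$ be
the complete hyperbolic surface obtained by attaching funnels. The part of
the funnels within distance $1$ of $\Sigma$ has area $2kL\sinh1$.

\medskip
Take first $\delta_*=\delta$. A shortest closed geodesic of $\widehat\Sigma$
is simple, so all discs of radius $R=\ell/2$ in $\widehat\Sigma$ are
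embedded. Their area is $v=2\pi(\cosh R-1)$. Put
$$x=\frac{pL}{5(g-1)},$$
and assume for now that $x\leq\frac18$. Let
$f=\max(0,1-\operatorname{dist}(\cdot,\Sigma))$. Since $2kL\sinh 1\leq xA$,
$$\|f\|_2^2\geq A,\qquad \|\nabla f\|_2^2\leq xA,\qquad \|f\|_1\leq(1+x)A .$$
By Markov's inequality, the spectral measure of $f$ for the positive
Laplacian gives mass at least $A/2$ to $[0,2x]$.

Let $Q$ be the operator of integration over discs of radius $R$. It is a
function of the Laplacian. Its value at the spectral parameter $\nu(1-\nu)$,
for $0\leq\nu\leq\frac12$, is the Selberg transform
$$\int_{\operatorname{dist}(z,i)<R}(\operatorname{Im}z)^\nu\,dA\ \geq\ v\,e^{-\nu R},$$
computed in the upper half plane. If $\nu(1-\nu)\leq2x$, then $\nu\leq4x$.
Since the discs are embedded, Minkowski's inequality gives
$\|Qf\|_2\leq\sqrt v\,\|f\|_1$. Therefore
$$\frac A2\,v^2e^{-8xR}\ \leq\ \|Qf\|_2^2\ \leq\ v\,(1+x)^2A^2 .$$
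We obtain $\cosh(\ell/2)-1\leq\frac{81}{16}(g-1)e^{4x\ell}$, and so
$e^{\ell/2}\leq 11g\,e^{4x\ell}$. In other words,
$$(1-8x)\,\ell\leq\Lambda,\qquad\text{where}\quad \Lambda=2\log(11g).$$
The last inequality is trivial for $x>\frac18$. Letting $\ell\to L$, we find
\begin{equation}\label{quad}
L-\frac{8p}{5(g-1)}L^2\leq\Lambda\qquad\text{for all }\ 0<L<2\pi\sqrt T .
\end{equation}

Put $\epsilon=13p\log(11g)/(g-1)$ and suppose $\epsilon\leq1$. If $p>0$, the
left side of \eqref{quad} at $L=(1+\epsilon)\Lambda$ equals
$$\Lambda\Big(1+\epsilon-\frac{16}{65}\,\epsilon(1+\epsilon)^2\Big)>\Lambda .$$
Hence $2\pi\sqrt T\leq(1+\epsilon)\Lambda$. For $p=0$, the same bound is
immediate from \eqref{quad}. If $s\lambda-\delta$ is pseudoeffective on $Z$
and $0<s<12$, we may take $T=\frac{12}s-1$, so
\begin{equation}\label{first}
\frac{12}s-1\leq\frac{(1+\epsilon)^2\log^2(11g)}{\pi^2}.
\end{equation}

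\medskip
For $\delta_*=\delta_0$, the short geodesic must be nonseparating. Suppose
$L\geq2$ and $pL\leq g$. Let $G\subset H_1(Y;\mathbb F_2)$ be the span of
the $\gamma_i$. The image of $H_1(\Sigma;\mathbb F_2)$ in
$H_1(Y;\mathbb F_2)$ is the orthogonal complement $G^\perp$ for the
intersection form, and
$$\dim G^\perp/G\geq 2g-2k\geq g .$$
Let $\alpha$ be a shortest loop in $\Sigma$ with nonzero class in
$G^\perp/G$. It is a closed geodesic and is not a boundary circle. It is
simple, since otherwise it splits into two shorter loops, one of which has
nonzero class. It does not separate $Y$. We claim
\begin{equation}\label{short}
\operatorname{length}(\alpha)\leq C\log g
\end{equation}
for an absolute constant $C\geq2$. The proof uses a net, as in \cite{BPS}.

We may assume $\alpha$ is longer than $\frac12$. The points of
$\widehat\Sigma$ of injectivity radius less than $\frac14$ form disjoint
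annuli in the interior of $\Sigma$, about geodesics shorter than $\frac12$
\cite[Chapter 4]{Bu}. By the minimality of $\alpha$, the classes of these
geodesics lie in $G$. So, if $\Sigma'\subset\Sigma$ is the complement of the
annuli, the image of $H_1(\Sigma';\mathbb F_2)$ is still $G^\perp$.

Choose a maximal set of points of $\Sigma'$ at mutual distances at least
$1$. The discs of radius $\frac14$ about them are embedded and disjoint, and
lie in a region of area at most $A+2g\sinh 1$. So there are $O(g)$ points.
Form a graph by joining them by all geodesic arcs of length at most $3$. The
arcs lie in $\Sigma$ by convexity. Cutting a loop of $\Sigma'$ into pieces
of length at most $1$ shows that it is homotopic in $\Sigma$ to a loop of
the graph. Hence the homology of the graph maps onto $G^\perp/G$.

Keep a spanning forest and $g$ further edges whose fundamental cycles are
independent in $G^\perp/G$. This subgraph has $O(g)$ edges and first Betti
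number $g$, and each of its cycles is nonzero in $G^\perp/G$. A graph with
$e$ edges and first Betti number $g\geq2$ has a cycle with
$O(\frac eg\log g)$ edges \cite{BSz}. This proves \eqref{short}.

Now take $\ell=C\log g$ and $L=2\ell$. If $pL\leq g$, then \eqref{short}
contradicts the conclusion of the Proposition. So $2\pi\sqrt T\leq L$
whenever $\kappa-T\delta_0$ is pseudoeffective on $Z$. If
$s\lambda-\delta_0$ is pseudoeffective, we may take $T=1/s$, because
$\kappa-\lambda$ is nef. Thus $s\geq\pi^2/(C\log g)^2$. Together with
\eqref{first}, we have proved the main result.

\begin{theorem}\label{main}
Let $Z\subset\Mb$ be an irreducible subvariety of codimension $p$ which
meets $M_g$.
\begin{enumerate}
\item[(i)] If $\epsilon=\dfrac{13\,p\log(11g)}{g-1}$ is at most $1$, then
$$s(Z)\ \geq\ \frac{12\pi^2}{\pi^2+(1+\epsilon)^2\log^2(11g)}\ .$$
\item[(ii)] There is an absolute constant $c>0$ such that $p\leq cg/\log g$
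implies
$$s_0(Z)\ \geq\ \frac{c}{\log^2 g}\ .$$
\end{enumerate}
\end{theorem}

In particular, uniformly over all subvarieties of codimension $o(g/\log g)$,
$$s(Z)\geq\frac{12\pi^2-o(1)}{\log^2g}\ .$$
The order cannot be improved. By \cite[Theorem 1.1]{BG}, $\Mb$ carries an
effective $\mathbb Q$-divisor of class $s\lambda-\delta$ with
$s=O(1/\log^2g)$. For every $Z$ in the range of (ii) which is not contained
in that divisor, both $s(Z)$ and $s_0(Z)$ therefore have order exactly
$1/\log^2g$. The lower bounds apply as well to special loci, such as the
$d$-gonal locus when its codimension $g+2-2d$ is in the stated range.

For $p=0$, the order $1/\log^2g$ is due to Bakker and Grushevsky. So is the
use of plumbing discs as test curves: they plumb along a single annulus
supplied by Buser and Sarnak \cite{BuS} and estimate the curvature of the
Hodge metric. Such a disc will not lie in $Z$. The new points here are a
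metric on $\kappa$ which is exactly flat on plumbing polydiscs, and an
extremal problem in which $p$ cylinders absorb the $p$ conditions imposed by
$Z$. The polydiscs are the complex earthquakes of \cite{Mc}. The integral in
\eqref{var} is the Liouville action, whose relation to grafting appears in
\cite{KS} by way of renormalized volume. The length condition of Lemma
\ref{min} is that of Zwiebach's minimal area problem \cite{Zw}.

\section{Other bounds}
By Diaz \cite{Di}, a subvariety of dimension at least $g-1$ must meet the
boundary. Its slope can be bounded from below in this whole range by an
algebraic argument. We look for curves in $Z$ which carry two sections whose
difference has small height.

Let $d=\dim Z\geq g-1$, and let $B$ be as in Section \ref{metrics}. Suppose
$\kappa-T\delta$ is pseudoeffective on $Z$. For rational $0<t<T$, write
$$\kappa-t\delta\sim_{\mathbb Q}H+D$$
on $B$, with $H$ ample and $D$ effective. Let $U\subset B^\circ$ be a smooth
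dense open set disjoint from $D$. Let $J\to U$ be the relative Jacobian, and
let $W\subset J$ be the locus of differences $x-y$. It is irreducible of
dimension
$$n=d+2>g .$$

After shrinking $U$, embed $J$ in $\mathbb P^r\times U$ by a symmetric line
bundle which represents a multiple of the principal polarization. Let
$\overline J$ be the closure in $\mathbb P^r\times B$, and let
$M=\mathcal O(1)$. Then $M$ is globally generated and $M+H$ is ample.
Shrinking $U$ again, we may assume that $[2]^*M\cong M^4$ on $J$, and that
$B\smallsetminus U$ is the support of an effective Cartier divisor
proportional to $H$. On a normal model where $[2]$ extends, $[2]^*M-4M$ is
bounded on both sides by multiples of the pullback of this divisor.

For $N$ a power of $2$, let $M_N=N^{-2}[N]^*M$. It is a semiample class on a
projective model of $J$ which dominates $\overline J$ and on which $[N]$
extends. Tate's telescoping sum gives a constant $c_0$ with
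\begin{equation}\label{tate}
|M_N\cdot\Gamma-\hat h(\Gamma)|\leq c_0N^{-2}\,H\cdot\Gamma
\end{equation}
for all $N$ and all complete irreducible curves $\Gamma$ meeting $J$. Here
$\hat h(\Gamma)=\lim M_N\cdot\Gamma$ is the N\'eron--Tate height over the
function field of $\Gamma$.

On the closure of $W$, consider the nonnegative numbers
$$a_j=M_N^{\,j}\,H^{n-j}\cdot \overline W .$$
The number $a_2$ is $H^d$ times the degree of a general fiber of $W\to U$.
It is positive and independent of $N$.

We claim $a_n\to0$ as $N\to\infty$. Fix a chain of $g-2$ steps from
$\overline J$ down to $\overline W$ in which each variety is a component of
a divisor of class $m(M+H)$ on the preceding one, for some $m$. Since all
the classes involved are nef,
$$a_n\leq m^{g-2}M_N^{\,n}(M+H)^{g-2}\leq m^{g-2}M_N^{\,n}\big(M_N+(2c_0+1)H\big)^{g-2}.$$
For the second inequality, \eqref{tate} shows that $M_N+2c_0H-M$ is
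nonnegative on general complete intersection curves, hence on products of
nef classes. As $[N]$ has degree $N^{2g}$, the projection formula gives
$$M_N^{\,i}H^{d+g-i}=N^{2g-2i}M^iH^{d+g-i}.$$
Only terms with $i\geq n>g$ occur above, and the claim follows.

Let $\eta>0$. For large $N$, there is then an index $2\leq j<n$ with $a_j>0$
and $a_{j+1}\leq\eta a_j$. Since $M_N$ and $H$ are semiample, the class
$M_N^{\,j}H^{n-1-j}\cdot\overline W$ is represented by an effective
$1$-cycle whose components all meet $W$ away from the zero section. Some
component $\Gamma$ has $H\cdot\Gamma>0$ and
$M_N\cdot\Gamma\leq\eta\,H\cdot\Gamma$. By \eqref{tate}, for $N$ large,
$$\hat h(\Gamma)\leq2\eta\,H\cdot\Gamma .$$

Pass to a smooth complete curve $S$ covering $\Gamma$ over which the
corresponding point of the Jacobian is $x-y$, for distinct sections $x,y$ of
the family. Degrees and heights are multiplied by the same factor. Work on
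the minimal regular semistable model over $S$, with relative dualizing sheaf
$\omega$. Let $\Phi$ be a vertical $\mathbb Q$-divisor for which $x-y+\Phi$
is orthogonal to all components of fibers. By the intersection formula for
the height pairing \cite{Hr}, the number $h=-(x-y+\Phi)^2$ is a fixed
positive multiple of $\hat h$. So $h\leq c_2\eta\,H\cdot S$, with $c_2$
independent of $\eta$. By adjunction,
$$h=\omega\cdot x+\omega\cdot y+2\,x\cdot y+\Phi^2 .$$
Each singular fiber contributes to $-\Phi^2$ the effective resistance of its
dual graph between the components met by $x$ and $y$. The resistance is at
most the number of edges. Hence $-\Phi^2\leq\delta\cdot S$, and
$$\omega\cdot x+\omega\cdot y\leq\delta\cdot S+h .$$
The Hodge index theorem gives $(\omega-(2g-2)x)^2\leq0$. This is the
classical inequality $\kappa\cdot S\leq4g(g-1)\,\omega\cdot x$, and the same
holds for $y$. The image of $S$ is not contained in $D$, so
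$$t\,\delta\cdot S+H\cdot S\ \leq\ \kappa\cdot S\ \leq\
2g(g-1)\big(\delta\cdot S+c_2\eta\,H\cdot S\big).$$
For small $\eta$, this forces $t<2g(g-1)$. Thus $T\leq2g(g-1)$, and
substituting $T=\frac{12}s-1$ gives our second bound.

\begin{theorem}\label{diaz}
If $Z\subset\Mb$ is irreducible, meets $M_g$, and has dimension at least
$g-1$, then
$$s(Z)\geq\frac{12}{2g^2-2g+1}\ .$$
\end{theorem}

Theorem \ref{diaz} contains the theorem of Diaz, since a subvariety which
misses the boundary has slope $0$. Pairs of points are also the basis of the
proof of Diaz's theorem in \cite{GK}. The comparison of intersection numbers
under $[N]$ is familiar from height inequalities, see \cite{DGH}.

Two questions are left open. When $p$ is much larger than $g/\log g$, we
have nothing better than Theorem \ref{diaz}. Also, the constant $12\pi^2$ in
Theorem \ref{main} comes from the area bound $2\log g+O(1)$ for the systole,
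and we do not claim that it is optimal. We expect, but have not proved, that
nothing is lost in passing to a subvariety of small codimension.

\begin{conjecture}
Uniformly over all $Z$ of codimension $o(g/\log g)$ which meet $M_g$,
$$s(Z)\geq(1-o(1))\,s(\Mb).$$
\end{conjecture}

\end{document}
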